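# The exact order of the error in masked covariance estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\hat\Sigma_n$ be the sample covariance matrix of $n$ independent $N(0,\Sigma)$ vectors in $\mathbb R^p$, and let $M$ be a symmetric mask. We determine the worst case over $\Sigma$ of $\mathbb E\|M\circ(\hat\Sigma_n-\Sigma)\|/\|\Sigma\|$, up to universal constants, for every $M$, $n$ and $p$. In particular, order $m+\log p$ samples suffice to estimate an arbitrary pattern with $m$ entries per row. Levina and Vershynin needed $m\log^6p$ samples, and Chen, Gittens and Tropp needed $m\log^2p$. We also prove a dimension-free bound that adapts to $\Sigma$, and obtain the sharp constant for sparse masks. The main tool is a two-sided estimate, with no logarithmic factor, for the norm of an arbitrary centered Gaussian matrix with independent rows.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent $N(0,\Sigma)$ vectors in $\mathbb R^p$, and let $M=(m_{ij})$ be a fixed real symmetric matrix. Put
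$$\hat\Sigma_n=\frac1n\sum_{k=1}^nX_kX_k^T,\qquad \Delta=M\circ(\hat\Sigma_n-\Sigma),$$
where $\circ$ is the entrywise product.

We write $|x|$ for the Euclidean norm, $\|A\|$ for the operator norm, $\|A\|_F$ for the Frobenius norm, $\|A\|_{1,2}$ for the largest Euclidean norm of a column, and $\|A\|_{\max}=\max|a_{ij}|$. For a random matrix or vector, $\|W\|_{L^q}=(\mathbb E\|W\|^q)^{1/q}$. The letter $C$ and the constants in $\lesssim$ and $\asymp$ are universal.

### Previous results

Levina and Vershynin [14] proved
$$\mathbb E\|\Delta\|\lesssim\log^3(2p)\Big(\frac{\|M\|_{1,2}}{\sqrt n}+\frac{\|M\|}n\Big)\|\Sigma\|, \tag{1}$$
and suggested that the exponent $3$ can be reduced to $1/2$. To our knowledge, the best bound stated for general masks is that of Chen, Gittens and Tropp [9]. With $\theta=\|\Sigma\|_{\max}/\|\Sigma\|$ and $p\ge3$, it reads
$$\|\Delta\|_{L^2}\lesssim\Big(\|M\|_{1,2}\sqrt{\frac{\theta\log p}n}+\frac{\theta\|M\|\log p\,\log(np)}n\Big)\|\Sigma\|. \tag{2}$$

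Better rates are known for special masks. The rate $\sqrt{(m+\log p)/n}$ was obtained for tapered bands by Cai, Zhang and Zhou [8], and for localization masks on grids by Sun, Chen and Qiu [17]. Koltchinskii and Lounici [11] found the exact order for the all-ones mask.

The general inequalities of Bandeira, Boedihardjo and van Handel [2] can also be applied to this problem, conditionally after decoupling. They leave an additive error term with a factor $\log^{3/2}$ of the dimension. See [3] for recent work on the logarithms in such inequalities.

### New results

Let $\sigma_1\ge\dots\ge\sigma_p$ be the Euclidean norms of the rows of $M$, and let $b_1\ge\dots\ge b_p$ be their supremum norms. The two lists are sorted separately. Define
$$\Phi_n(M)=\|M\|+\max_{i\le p}\sqrt{n+\log i}\,\big(\sigma_i+b_i\sqrt{\log i}\big).$$

**Theorem 1 (exact order).** For all $n$, $p$ and $M$,
$$\sup_{\|\Sigma\|\le1}\mathbb E\|\Delta\|\asymp\frac{\Phi_n(M)}n.$$
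The supremum is attained at $\Sigma=I$.

For $n\ge\log p$ this gives
$$\mathbb E\|\Delta\|\lesssim\Big(\frac{\|M\|_{1,2}+\|M\|_{\max}\sqrt{\log p}}{\sqrt n}+\frac{\|M\|}n\Big)\|\Sigma\|.$$
Neither of the norms in (1) carries a logarithm any more. This is stronger than (1) with exponent $1/2$. Without a restriction on $n$, Theorem 1 shows that the best exponent in (1) is exactly $1$, as the error for $n=1$ and $M=\Sigma=I$ is of order $\log p$.

Suppose $M$ is a $0/1$ mask with no zero row, whose fullest row has $m$ ones. By Theorem 1, the sample size needed for worst-case relative error $\varepsilon\le1$ is of order $\varepsilon^{-2}(m+\log p)$, whatever the pattern.

The next bound adapts to $\Sigma$ and controls all moments.

**Theorem 2 (dimension-free bound).** Let $\Sigma\neq0$, $D=\operatorname{diag}(\Sigma_{11},\dots,\Sigma_{pp})/\|\Sigma\|$ and $r=\operatorname{tr}\Sigma/\|\Sigma\|$. For $q\ge2$ and $L=q+\log r$,
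$$\|\Delta\|_{L^q}\lesssim\frac{\|\Sigma\|}n\Big[\|D^{1/2}MD^{1/2}\|+\sqrt{n+L}\,\big(\|D^{1/2}M\|_{1,2}+\|M\|_{\max}\sqrt L\big)\Big].$$

By Markov's inequality, the same bound holds for $\|\Delta\|$ with probability at least $1-e^{-q}$.

For a $0/1$ mask, define the local effective rank $r_M=\max_i\sum_jm_{ij}\Sigma_{jj}/\|\Sigma\|$. It bounds the spectral radius of $MD$, so Theorem 2 gives
$$\|\Delta\|_{L^q}\lesssim\Big(\sqrt{\frac{r_M+L}n}+\frac{r_M+L}n\Big)\|\Sigma\|.$$
For the all-ones mask this is the upper bound of [11]. Theorem 2 also yields an improvement of (2) for all values of the parameters.

**Corollary 3.** Let $\ell=\log(ep)$. Put $\kappa=1$ if $n\ge\ell$, and $\kappa=\ell$ otherwise. Then
$$\|\Delta\|_{L^2}\lesssim\Big(\|M\|_{1,2}\sqrt{\frac{\theta\ell}n}+\frac{\theta\|M\|\kappa}n\Big)\|\Sigma\|.$$

For sparse masks we obtain the sharp constant.

**Theorem 4 (sharp constant).** Suppose $\|M\|_{\max}\le1$ and $\max_i\sum_j|m_{ij}|\le m$ for an integer $m\ge1$. For $0<\varepsilon\le1$ and $\mu=\sqrt m+C\sqrt{\log(2p)/\varepsilon}$,
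$$\mathbb E\|\Delta\|\le(1+\varepsilon)\Big(\frac{2\mu}{\sqrt n}+\frac{\mu^2}n\Big)\|\Sigma\|.$$

When $m/\log(2p)\to\infty$, this gives $(1+o(1))(2\sqrt{m/n}+m/n)\|\Sigma\|$. That is the Bai–Yin value for a single $m\times m$ minor, the benchmark which motivated [14].

Theorems 1 and 2 rest on the following result.

**Theorem 5 (independent Gaussian rows).** Let $W$ have independent rows $w_i\sim N(0,K_i)$, $i\le N$, with arbitrary covariance matrices. For every $q\ge1$,
$$\|W\|_{L^q}\asymp\Big\|\sum_iK_i\Big\|^{1/2}+\big\|\max_i|w_i|\big\|_{L^q}.$$

The case of diagonal $K_i$, that is, of independent entries, is due to Latała, van Handel and Youssef [12]. For general $K_i$, the bounds in [1, 2] contain an additional dimension-dependent term.

### Sources of the ideas

Comparing trace moments with those of a homogeneous matrix is an idea of Bandeira and van Handel [4], sharpened by Brailovskaya and van Handel [6]. Lemma 6 below extends it to non-commuting covariances. Its first step is in the spirit of Buchholz [7]. The decomposition into doubly exponential scales adapts [12]. Combining random selection with Grothendieck factorization goes back to Bourgain–Tzafriri [5] and Kashin–Tzafriri; see [18]. The decoupling step is from [14].

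## 2. Standard facts

We use Wick's formula, the finite minimax theorem, symmetrization, and the contraction principle [13, Theorem 4.12]. We also use the following facts. The $\epsilon_i$ denote independent random signs.

**(F1)** (Gaussian concentration [13].) Let $g$ be a centered Gaussian vector in a finite-dimensional normed space, and let $s^2=\sup_{\|\phi\|_*\le1}\mathbb E\phi(g)^2$. For $q\ge1$,
$$s\sqrt q\lesssim\|g\|_{L^q}\le\mathbb E\|g\|+Cs\sqrt q.$$
In particular, $\|g\|_{L^2}\lesssim\mathbb E\|g\|$, and $w\sim N(0,K)$ satisfies $\|w\|_{L^q}\lesssim\sqrt{\operatorname{tr}K}+\sqrt{q\|K\|}$. We also recall that $\mathbb E\max_{l\le h}|g_l|\asymp\sqrt{\log(eh)}$ for independent standard normals $g_l$.

**(F2)** ([10, Theorem II.13].) If $G$ is an $a\times b$ standard Gaussian matrix, then $\delta=\|(GG^T)^{1/2}-\sqrt b\,I\|$ satisfies $\mathbb P(\delta>\sqrt a+t)\le2e^{-t^2/2}$. Hence $\|\delta\|_{L^q}\le\sqrt a+C\sqrt q$.

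**(F3)** (Rudelson [16], applied in the span of the vectors.) For any vectors $z_1,\dots,z_N$,
$$\mathbb E\Big\|\sum_i\epsilon_iz_iz_i^T\Big\|\lesssim\sqrt{\log(e+N)}\,\max_i|z_i|\,\Big\|\sum_iz_iz_i^T\Big\|^{1/2}.$$

**(F4)** (Little Grothendieck theorem [15, §5].) Given finitely many vectors $z_j$, let $R=\max_\pm|\sum_j\pm z_j|$. There is a probability vector $(\mu_j)$ such that $|\sum_jx_jz_j|^2\le2R^2\sum_j\mu_jx_j^2$ for all real $x_j$.

**(F5)** For nonnegative random variables $\xi_1,\xi_2,\dots$ and $q\ge1$,
$$\big\|\max_i\xi_i\big\|_{L^q}\lesssim B:=\max_i\|\xi_i\|_{L^{q+\log i}}.$$
Indeed, $\max_i\xi_i^q\le(e^2B)^q+\sum_i\xi_i^q\,(\xi_i/(e^2B))^{\log i}$, and the $i$th summand has expectation at most $B^qi^{-2}$.

## 3. Gaussian matrices with independent rows

### 3.1. A trace inequality

Let $\mathcal V$ be a finite set of letters, and let $\mathcal F$ be a finite family of nonempty cyclic words in these letters. The *incidence graph* joins $v\in\mathcal V$ to $f\in\mathcal F$ when $v$ occurs in $f$. For $\mathbf i\in[N]^{\mathcal V}$ and $f=(v_1,\dots,v_s)$, write
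$$t_f(\mathbf i)=\operatorname{tr}(K_{i_{v_1}}\cdots K_{i_{v_s}}).$$

**Lemma 6.** Let $K_1,\dots,K_N$ be positive semidefinite operators on a Euclidean space $H$, with $\|K_i\|\le1$, $\|\sum_iK_i\|\le a$ and $\operatorname{tr}K_i\le b$. If the incidence graph is connected, then
$$\Big|\sum_{\mathbf i\in[N]^{\mathcal V}}\prod_{f\in\mathcal F}t_f(\mathbf i)\Big|\le N\,a^{|\mathcal V|-1}b^{|\mathcal F|}.$$

*Proof.* **Step 1: sums of operator products.** Consider a sum
$$\sum_{\mathbf i}T_1(i_{v(1)})\cdots T_k(i_{v(k)})$$
of products of composable linear maps between Euclidean spaces. Call $v(t)$ the label of the $t$th factor, and assume that each label occurs at least twice. We claim that the norm of the sum is at most the product of the following costs:

- $\|\sum_iT_t(i)T_t(i)^T\|^{1/2}$ for the leftmost factor with a given label;
- $\|\sum_iT_t(i)^TT_t(i)\|^{1/2}$ for the rightmost factor with that label;
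- $\max_i\|T_t(i)\|$ for every other factor.

To see this, give each label an auxiliary tensor factor $\mathbb R^N$, present between its leftmost and rightmost occurrences. Replace the three kinds of factors by
$$\sum_ie_i^T\otimes T_t(i),\qquad\sum_ie_i\otimes T_t(i),\qquad\sum_ie_ie_i^T\otimes T_t(i),$$
respectively, each acting as the identity on the other auxiliary factors. The product of these operators equals the original sum, and their norms are the stated costs. Fixed, unlabelled factors may also be inserted, at the cost of their norms.

**Step 2: writing the traces as one operator product.** Choose a spanning tree of the incidence graph, rooted at a letter $v_0$. Each word has a parent letter; rotate the word so that it begins with this letter. Each letter $u\ne v_0$ has a parent word; mark one occurrence of $u$ in that word. A marked position is never the first position of a word.

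Put $h_i=\sum_lK_i^{1/2}e_l\otimes e_l\in H\otimes H$. Then
$$|h_i|^2=\operatorname{tr}K_i\le b,\qquad \operatorname{tr}(K_iB)=h_i^T(B\otimes I)h_i.$$

For a node $x$ of the tree, let $\tau_x$ be the product of $t_f(\mathbf i)$ over all words $f$ in the subtree rooted at $x$. For a letter $u$, $\tau_u$ is the product of the $\tau_f$ over the children $f$ of $u$. For a word $f=(v_1,\dots,v_s)$,
$$\tau_f=h_{i_{v_1}}^T\,(B_2\cdots B_s\otimes I)\,h_{i_{v_1}},$$
where, with $u=v_l$,
$$B_l=\begin{cases}K_{i_u}&\text{if position $l$ is unmarked},\\ K_{i_u}^{1/2}\,(I_H\otimes\tau_u)\,K_{i_u}^{1/2}&\text{if position $l$ is marked}.\end{cases}$$
Here the scalar $\tau_u$ is regarded as a map $\mathbb R\to\mathbb R$.

Expand these formulas recursively, using $I\otimes(AB)=(I\otimes A)(I\otimes B)$. This writes $\tau_{v_0}=\prod_ft_f(\mathbf i)$ as a single operator product, whose pattern does not depend on $\mathbf i$. Up to tensoring with identities, each factor is one of $h_{i_u}$, $h_{i_u}^T$, $K_{i_u}$, $K_{i_u}^{1/2}$; give it the label $u$. There are exactly $2|\mathcal F|$ factors of the first two types.

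**Step 3: the costs.** Let $u\neq v_0$. All factors $h_{i_u}$ and $h_{i_u}^T$ come from children of $u$, so they lie between the two factors $K_{i_u}^{1/2}$. Hence the leftmost and rightmost factors labelled $u$ are of type $K_{i_u}$ or $K_{i_u}^{1/2}$. Each of these two costs at most $\sqrt a$, because $\sum_iK_i^2\preceq\sum_iK_i\preceq aI$.

Fix $i_{v_0}$ and apply Step 1 to the other labels. The factors of type $h$ or $h^T$ cost at most $\sqrt b$ each, and all remaining factors cost at most $1$. The total is at most $a^{|\mathcal V|-1}b^{|\mathcal F|}$. Now sum over $i_{v_0}$. ∎

**Proposition 7.** In the setting of Theorem 5,
$$\mathbb E\|W\|\lesssim\Big\|\sum_iK_i\Big\|^{1/2}+\max_i(\operatorname{tr}K_i)^{1/2}+\max_i\|K_i\|^{1/2}\sqrt{\log(eN)}.$$

*Proof.* Normalize so that $\max_i\|K_i\|=1$. Put $a=\lceil\|\sum_iK_i\|\rceil$ and $b=\lceil\max_i\operatorname{tr}K_i\rceil$. With $i_{k+1}=i_1$,
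$$\mathbb E\operatorname{tr}(WW^T)^k=\sum_{i_1,\dots,i_k}\mathbb E\prod_{t=1}^k\langle w_{i_t},w_{i_{t+1}}\rangle.$$

The product has $2k$ slots for vectors. Let $\alpha$ be the matching which joins, for each $t$, the two slots carrying $i_t$. Let $\beta$ join the two slots of each inner product. Wick's formula gives a sum over pairings $\pi$ of the slots, in which a pair contributes $\mathbb Ew_iw_j^T=\mathbf 1_{i=j}K_i$.

For a given $\pi$, the row index must be constant on each cycle of $\pi\cup\alpha$. Take these cycles as the letters. Summing over coordinates turns each cycle of $\pi\cup\beta$ into a trace, with one matrix $K_i$ for each pair of $\pi$ on that cycle. Take these cycles as the words. The incidence graph is connected because $\alpha\cup\beta$ is a single cycle.

By Lemma 6, $\pi$ contributes at most $Na^{|\mathcal V|-1}b^{|\mathcal F|}$. For an $a\times b$ standard Gaussian matrix $G$, the same pairing contributes exactly $a^{|\mathcal V|}b^{|\mathcal F|}$. Therefore
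$$\mathbb E\|W\|^{2k}\le\frac Na\,\mathbb E\operatorname{tr}(GG^T)^k\le N\,\mathbb E\|G\|^{2k}.$$
Take $k=\lceil\log(eN)\rceil$ and use (F2). ∎

### 3.2. Proof of Theorem 5

The lower bound follows from $\|W\|\ge\max_i|w_i|$ and $\|\sum_iK_i\|\le\mathbb E\|W\|^2\lesssim(\mathbb E\|W\|)^2$.

For the upper bound, the parameter $s$ of (F1) for $W$ equals $\max_i\|K_i\|^{1/2}$, and $s\sqrt q\lesssim\|\max_i|w_i|\|_{L^q}$. So it suffices to treat $q=1$.

Order the rows so that $\|K_i\|$ is nonincreasing. Projecting each row on a top eigenvector of its covariance shows that $\mathbb E\max_j|w_j|\gtrsim\sqrt{\|K_i\|\log(ei)}$ for every $i$. By (F1), also $\mathbb E\max_j|w_j|\gtrsim\sqrt{\operatorname{tr}K_i}$. After rescaling, it is therefore enough to prove $\mathbb E\|W\|\lesssim1$ under the assumptions
$$\sum_iK_i\preceq I,\qquad\operatorname{tr}K_i\le1,\qquad\|K_i\|\le\frac1{\log(ei)}. \tag{3}$$
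By (F1) and (F5), these imply $\mathbb E\max_i|w_i|^2\lesssim1$.

**The decomposition.** Let $N_k=3^{10^k}$. We construct increasing sets $I_k\subset[N]$ and increasing orthogonal projections $P_k$. Start with $I_{-1}=\emptyset$, $P_{-2}=P_{-1}=0$ and $I_0=\{i\le N_0\}$. Given $I_k$ with $k\ge0$, let $P_k$ project onto the span of all eigenvectors of the $K_i$, $i\in I_k$, with eigenvalue greater than $N_k^{-3}$. Then set
$$I_{k+1}=I_k\cup\{i\le N_{k+1}\}\cup\{i:\operatorname{tr}(P_kK_i)>N_k^{-5}\}.$$

By induction,
$$|I_k|\le3N_k,\qquad\sum_i\operatorname{tr}(P_kK_i)\le\operatorname{rank}P_k\le3N_k^4. \tag{4}$$
Indeed, the first bound and (3) give the second. The second shows that the last set in the definition of $I_{k+1}$ has at most $3N_k^9\le N_{k+1}$ elements, so $|I_{k+1}|\le3N_{k+1}$.

The sets $E_k=I_k\setminus I_{k-1}$ partition $[N]$. For $i\in E_k$, write
$$w_i=(P_k-P_{k-2})w_i+(I-P_k)w_i+P_{k-2}w_i.$$
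Let $W=W^{(1)}+W^{(2)}+W^{(3)}$ be the corresponding decomposition, with rows $w_i^{(1)},w_i^{(2)},w_i^{(3)}$.

**The first part.** Let $W_k$ have rows $w_i^{(1)}$, $i\in E_k$. For $k$ of a fixed parity, these blocks use disjoint sets of rows and have mutually orthogonal row spaces. Hence $\|W^{(1)}\|\le2\max_k\|W_k\|$.

For $i\in E_k$ we have $\|K_i\|\le10^{1-k}$, because $i>N_{k-1}$ when $k\ge1$. Also $\log(e|E_k|)\lesssim10^k$. Proposition 7 gives $\mathbb E\|W_k\|\lesssim1$, and then (F1) gives $\|W_k\|_{L^{2+\log(k+1)}}\lesssim1$. By (F5), $\|W^{(1)}\|_{L^2}\lesssim1$.

**The second part.** For $i\in E_k$, the covariance $K_i'$ of $w_i^{(2)}$ has norm at most $N_k^{-3}$ and trace at most $1$. The diagonal of the Gram matrix $W^{(2)}(W^{(2)})^T$ has norm at most $\max_i|w_i|^2$. For its off-diagonal part $O$, group the pairs $(i,j)$ by the least $k$ with $i,j\in I_k$. This gives
$$\mathbb E\|O\|_F^2=\sum_{i\ne j}\operatorname{tr}(K_i'K_j')\le\sum_k|I_k|^2N_k^{-3}\lesssim1.$$
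Hence $\|W^{(2)}\|_{L^2}\lesssim1$.

**The third part.** The rows with $k\le1$ vanish. If $k\ge2$ and $i\in E_k$, then $i\notin I_{k-1}$, so $\mathbb E|w_i^{(3)}|^2\le N_{k-2}^{-5}$. Put $Z=(W^{(3)})^TW^{(3)}$. By independence and (4),
$$\mathbb E\|Z-\mathbb EZ\|_F^2\le\sum_i\mathbb E|w_i^{(3)}|^4\le3\sum_i\big(\mathbb E|w_i^{(3)}|^2\big)^2\le\sum_{k\ge2}\frac9{N_{k-2}}\lesssim1.$$
For a unit vector $x$, the identity $W^{(3)}=W-W^{(1)}-W^{(2)}$ gives
$$\langle x,(\mathbb EZ)x\rangle^{1/2}=\|W^{(3)}x\|_{L^2}\le1+\|W^{(1)}\|_{L^2}+\|W^{(2)}\|_{L^2}\lesssim1.$$
Thus $\mathbb E\|W^{(3)}\|^2=\mathbb E\|Z\|\lesssim1$, which completes the proof. ∎

## 4. Proof of Theorem 1

### 4.1. The decoupled matrix

For a rectangular matrix $A=(a_{ij})$, define
$$\Gamma(A)=\big(a_{ij}\langle x_i,y_j\rangle\big)_{i,j},$$
where all $x_i,y_j$ are independent $N(0,I_n)$ vectors. Let $\Gamma_i$ be the $i$th row of $\Gamma(A)$. Let $a_i$ be the $i$th row of $A$, and $a^j$ its $j$th column.

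**Proposition 8.** For $q\ge1$,
$$\|\Gamma(A)\|_{L^q}\asymp\|A\|+\big\|\max_j|a^j||y_j|\big\|_{L^q}+\big\|\max_i|\Gamma_i|\big\|_{L^q}. \tag{5}$$
Consequently, with $q_i=q+\log i$,
$$\|\Gamma(A)\|_{L^q}\lesssim\|A\|+\max_j\sqrt{n+q_j}\,|a^j|+\max_i\sqrt{n+q_i}\,\big(|a_i|+\|a_i\|_\infty\sqrt{q_i}\big). \tag{6}$$

*Proof.* Given the $y_j$, the rows $\Gamma_i$ are independent centered Gaussian vectors. The sum of their covariances has $(j,l)$ entry $\langle a^j,a^l\rangle\langle y_j,y_l\rangle$. It therefore equals $UU^T$, where $U$ has rows $a^j\otimes y_j$.

The rows of $U$ are again independent centered Gaussian vectors, and their covariances sum to $AA^T\otimes I_n$. Apply Theorem 5 conditionally to $\Gamma(A)$, and then to $U$. This proves (5).

Conditioning on $x_i$ shows that $|\Gamma_i|$ has the law of $|x_i|\,|a_i\circ g|$, where $g$ is an independent standard Gaussian vector. Now (6) follows from (F1) and (F5). ∎

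Let $X$ be the $p\times n$ data matrix, so that $n\Delta=M\circ(XX^T-n\Sigma)$, and let $Y$ be an independent copy of $X$. The substitution $(X,Y)\mapsto(X+Y,X-Y)/\sqrt2$ shows that
$$XX^T-YY^T\overset d=XY^T+YX^T. \tag{7}$$
By Jensen's inequality,
$$n\|\Delta\|_{L^q}\le2\|M\circ XY^T\|_{L^q}. \tag{8}$$
When $\Sigma=I$, the matrix $M\circ XY^T$ is $\Gamma(M)$.

### 4.2. The identity is the worst case

Let $\Sigma\preceq I$. Let $X'$ be independent of $X$, with independent $N(0,I-\Sigma)$ columns. Then $G=X+X'$ is a standard Gaussian matrix, and
$$\mathbb E[GG^T-nI\mid X]=XX^T-n\Sigma.$$
By Jensen's inequality, $\mathbb E\|\Delta\|$ is largest at $\Sigma=I$. In the rest of this section, $\Sigma=I$ and $\mathcal E=n\,\mathbb E\|\Delta\|$.

### 4.3. Upper bound

Each index has a rank in the list $(\sigma_i)$ and a rank in the list $(b_i)$. Reorder the indices by the smaller of the two ranks. At most $2k$ indices have smaller rank at most $k$. So the row now in position $i$ has Euclidean norm at most $\sigma_{\lceil i/2\rceil}$ and supremum norm at most $b_{\lceil i/2\rceil}$.

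Apply (8) and (6) with $q=1$. Since $M$ is symmetric and $b_k\le\sigma_k$, we obtain $\mathcal E\lesssim\Phi_n(M)$.

### 4.4. Lower bound

For each $S\subset[p]$, the $S\times S^c$ blocks of $n\Delta$ and of $\Gamma(M)$ have the same law. Averaging over a uniformly random $S$ shows that the off-diagonal part of $\Gamma(M)$ has expected norm at most $4\mathcal E$. By (7), its diagonal part has expected norm at most $\mathcal E$. Hence $\mathbb E\|\Gamma(M)\|\le5\mathcal E$.

Since $\mathbb E\max_{j\le k}|y_j|\gtrsim\sqrt{n+\log k}$, formula (5) gives
$$\mathcal E\gtrsim\|M\|+\max_k\sigma_k\sqrt{n+\log k}. \tag{9}$$

It remains to show that $\mathcal E\gtrsim b_k\sqrt{(n+\log k)\log k}$ for each $k$. Choose $k$ entries of $M$, in distinct rows, of modulus at least $b_k$.

If one column contains at least $\sqrt k$ of them, then $\sigma_1\ge k^{1/4}b_k$. In this case (9) gives $\mathcal E\gtrsim k^{1/4}\sqrt n\,b_k$, which suffices.

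Otherwise, some $h\ge\sqrt k$ of these entries lie in distinct columns. The corresponding entries of $\Gamma(M)$ are independent, so
$$\mathcal E\gtrsim b_k\,\mathbb E\max_{l\le h}|g_l||x_l|,$$
with independent $g_l\sim N(0,1)$ and $x_l\sim N(0,I_n)$. Form $s=\lfloor\sqrt h\rfloor$ disjoint groups of $s$ indices. In each group select the index with the largest $|g_l|$. Among the selected indices, take the one with the largest $|x_l|$. By independence,
$$\mathbb E\max_{l\le h}|g_l||x_l|\ge\mathbb E\max_{l\le s}|g_l|\cdot\mathbb E\max_{l\le s}|x_l|\gtrsim\sqrt{(n+\log k)\log k}.$$
This proves Theorem 1. ∎

## 5. Proofs of Theorem 2 and Corollary 3

Normalize so that $\|\Sigma\|=1$, and delete any coordinates of variance zero. Then $d_j=\Sigma_{jj}\in(0,1]$. Let $\Omega=D^{-1/2}\Sigma D^{-1/2}$ be the correlation matrix. We write $B_{ST}$ for the submatrix of $B$ with rows in $S$ and columns in $T$. Empty maxima and norms are zero.

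Let $S\subset[p]$ contain each $j$ independently with probability $d_j$, so that $\mathbb E|S|=r$. The next lemma finds a large part of $S$ on which the correlation matrix has bounded norm.

**Lemma 9.** There is a random subset $S'\subset S$ such that $\|\Omega_{S'S'}\|\le100$ always, and $\mathbb P(j\in S')\ge d_j/2$ for every $j$.

*Proof.* Call a deterministic rule $S\mapsto S'\subset S$ admissible if $\|\Omega_{S'S'}\|\le100$ for every $S$. There are finitely many rules. By the minimax theorem, it suffices to find, for each probability vector $\lambda$, an admissible rule with
$$\sum_j\frac{\lambda_j}{d_j}\,\mathbb P(j\in S')\ge\frac12. \tag{10}$$
A suitable random choice among admissible rules then works for all $j$ at once.

Write $\Omega$ as the Gram matrix of unit vectors $z_j$. Then $\|\sum_jd_jz_jz_j^T\|=\|\Sigma\|=1$. Put $c_j=\sqrt{\lambda_j/d_j}$, so that $\mathbb E\sum_{j\in S}c_j^2=1$. Define
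$$R=\max_\pm\Big|\sum_{j\in S}\pm c_jz_j\Big|=\sup_{|x|\le1}\sum_{j\in S}c_j|\langle z_j,x\rangle|.$$
For fixed $x$, the last sum has mean $\sum_j\sqrt{\lambda_jd_j}\,|\langle z_j,x\rangle|\le1$, by Cauchy–Schwarz. Symmetrization and contraction each cost a factor $2$, and give
$$\|R\|_{L^2}\le1+4\Big\|\sum_{j\in S}\epsilon_jc_jz_j\Big\|_{L^2}=5.$$

For nonempty $S$, apply (F4) to $(c_jz_j)_{j\in S}$ to obtain $(\mu_j)$, and set
$$S'=\{j\in S:\ c_j^2>R^2\mu_j/50\}.$$
For all real $t_j$,
$$\Big|\sum_{j\in S'}t_jz_j\Big|^2\le2R^2\sum_{j\in S'}\frac{\mu_jt_j^2}{c_j^2}\le100\sum_{j\in S'}t_j^2,$$
so the rule is admissible. Finally, $\mathbb E\sum_{j\in S\setminus S'}c_j^2\le\mathbb ER^2/50\le1/2$, which gives (10). ∎

### Proof of Theorem 2

**Step 1: reduction to a random submask.** Let $(T,T')$ be an independent copy of $(S,S')$, both independent of $X,Y$. Put $\pi_j=\mathbb P(j\in S')$.

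For a unit vector $u$, define $\tilde u_j=\mathbf 1_{j\in S'}\sqrt{d_j}\,u_j/\pi_j$. Then $\mathbb E\tilde u=D^{1/2}u$ and $\mathbb E|\tilde u|^2\le2$. For a unit vector $v$, define $\tilde v$ in the same way from $T'$. For any fixed matrix $B$, Cauchy–Schwarz gives
$$\langle u,D^{1/2}BD^{1/2}v\rangle=\mathbb E\langle\tilde u,B\tilde v\rangle\le2\big(\mathbb E\|B_{S'T'}\|^2\big)^{1/2}.$$

Apply this to $B=M\circ\tilde X\tilde Y^T$, where $\tilde X=D^{-1/2}X$ and $\tilde Y=D^{-1/2}Y$. By Minkowski's inequality in $L^{q/2}$,
$$\|M\circ XY^T\|_{L^q}^2\le4\,\mathbb E_{S',T'}\|B_{S'T'}\|_{L^q}^2.$$
Here and below, the $L^q$ norms refer to the Gaussian variables only.

Fix $S'$ and $T'$. The columns of $\tilde X$ restricted to $S'$, and those of $\tilde Y$ restricted to $T'$, have covariance at most $100I$. Add independent centered Gaussian vectors to make these covariances equal to $100I$. Since $B$ is bilinear in $(\tilde X,\tilde Y)$, Jensen's inequality gives
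$$\|B_{S'T'}\|_{L^q}\le100\|\Gamma(M_{S'T'})\|_{L^q}\le100\|\Gamma(M_{ST})\|_{L^q}.$$
Together with (8), this yields
$$n^2\|\Delta\|_{L^q}^2\lesssim\mathbb E_{S,T}\|\Gamma(M_{ST})\|_{L^q}^2. \tag{11}$$

**Step 2: rows and columns of the submask.** We may assume $M\ne0$. Put
$$\Lambda=\|D^{1/2}MD^{1/2}\|,\qquad\sigma^2=\|D^{1/2}M\|_{1,2}^2=\max_i\sum_jd_jm_{ij}^2,\qquad b=\|M\|_{\max}.$$
Let $\ell_S=\log(e+|S|)$ and $Q=\max_{i\in S}\sum_{j\in T}m_{ij}^2$. Since $\log^2$ is concave on $[e,\infty)$, we have $\mathbb E\ell_S^2\le\log^2(e+r)\le L^2$.

The inequality $e^t\le1+2t$ on $[0,1]$ gives, for each $i$,
$$\mathbb E_T\exp\Big(b^{-2}\sum_{j\in T}m_{ij}^2\Big)\le\exp(2\sigma^2/b^2).$$
Summing over $i\in S$ and using Jensen's inequality, we obtain
$$\mathbb E_TQ\le2\sigma^2+b^2\ell_S. \tag{12}$$

Now apply (6) to $M_{ST}$. As $M$ is symmetric, the column term is handled by exchanging $S$ and $T$. Thus
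$$\begin{aligned}\mathbb E_{S,T}\|\Gamma(M_{ST})\|_{L^q}^2&\lesssim\mathbb E\|M_{ST}\|^2+\mathbb E\big[(n+q+\ell_S)\big(Q+b^2(q+\ell_S)\big)\big]\\&\lesssim\mathbb E\|M_{ST}\|^2+(n+L)(\sigma^2+b^2L).\end{aligned} \tag{13}$$

**Step 3: the norm of the submask.** Let $B$ be a fixed matrix with rows $B_1,\dots,B_p$, and let $\eta=\mathbb E\|\sum_{i\in S}B_iB_i^T\|$. Symmetrization, (F3) and Cauchy–Schwarz give
$$\eta\le\|D^{1/2}B\|^2+C\sqrt\eta\,\Big(\mathbb E\big[\ell_S\max_{i\in S}|B_i|^2\big]\Big)^{1/2}.$$
Therefore
$$\eta\lesssim\|D^{1/2}B\|^2+\mathbb E\big[\ell_S\max_{i\in S}|B_i|^2\big].$$

Use this first with $B=M_{[p]T}$, conditionally on $T$. Use it again with $B=MD^{1/2}$ and with $T$ in place of $S$. By (12),
$$\mathbb E\|M_{ST}\|^2\lesssim\mathbb E\|D^{1/2}M_{[p]T}\|^2+\mathbb E[\ell_SQ]\lesssim\Lambda^2+L\sigma^2+L^2b^2.$$
Inserting this into (13) and (11) proves Theorem 2. ∎

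### Proof of Corollary 3

We keep $\|\Sigma\|=1$, so that $D\preceq\theta I$.

Suppose first that $n<\ell$. Let $D_X$ be the $pn\times p$ block diagonal matrix whose blocks are the rows of $X$, written as columns. Then $M\circ XY^T=D_X^T(M\otimes I_n)D_Y$. By (F1) and (F5), $\|D_X\|_{L^2}\lesssim\sqrt{\theta\ell}$. By (8) and independence, $n\|\Delta\|_{L^2}\lesssim\theta\ell\|M\|$.

Now let $n\ge\ell$, and put $s=\|M\|_{1,2}$. Write $M=M'+M''$, where $M'$ keeps the entries of modulus greater than $s\sqrt\theta$. Each row of $M'$ has $\ell_1$ norm at most $s/\sqrt\theta$.

By (7) and (F1), each entry of $\hat\Sigma_n-\Sigma$ has $L^k$ norm at most $C\theta\sqrt{k(n+k)}/n$. The norm of a symmetric matrix is at most the largest $\ell_1$ norm of a row. Taking $k=2+\log p$ and using (F5), we get
$$\|M'\circ(\hat\Sigma_n-\Sigma)\|_{L^2}\lesssim s\sqrt{\theta\ell/n}.$$

The other part satisfies
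$$\|D^{1/2}M''D^{1/2}\|\le\theta\|M\|+s\sqrt\theta,\qquad\|D^{1/2}M''\|_{1,2}\le s\sqrt\theta,\qquad\|M''\|_{\max}\le s\sqrt\theta.$$
Apply Theorem 2 to $M''$ with $q=2$, noting that $L\lesssim\ell\le n$. ∎

## 6. Proof of Theorem 4

By §4.2 we may take $\Sigma=I$. Let $x_i$ be the rows of $X$. Then
$$\mathbb E\operatorname{tr}(n\Delta)^{2k}=\sum_{i_1,\dots,i_{2k}}\ \prod_tm_{i_ti_{t+1}}\ \mathbb E\prod_t\big(\langle x_{i_t},x_{i_{t+1}}\rangle-n\mathbf 1_{i_t=i_{t+1}}\big).$$
Apply Wick's formula as in Proposition 7. The centering removes exactly the pairings that join the two slots of some inner product. Each remaining pairing contributes
$$n^{|\mathcal F|}\sum_{\mathbf i\in[p]^{\mathcal V}}\prod_tm_{i_{v(t)}i_{v(t+1)}},$$
where $v(t)$ is the letter containing the two slots of $i_t$.

The edges $\{v(t),v(t+1)\}$ form a connected multigraph on $\mathcal V$. Take absolute values, bound the factors outside a spanning tree by $1$, and sum over the leaves successively. The contribution is at most $n^{|\mathcal F|}\,p\,m^{|\mathcal V|-1}$. For the $m\times m$ all-ones mask it equals $n^{|\mathcal F|}m^{|\mathcal V|}$. Hence, for an $m\times n$ standard Gaussian matrix $G$,
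$$\mathbb E\|n\Delta\|^{2k}\le\frac pm\,\mathbb E\operatorname{tr}(GG^T-nI)^{2k}\le p\,\mathbb E\|GG^T-nI\|^{2k}.$$

With $\delta$ as in (F2), we have $\|GG^T-nI\|\le2\sqrt n\,\delta+\delta^2$ and $\|\delta\|_{L^{4k}}\le\sqrt m+C\sqrt k$. Choose $k=\lceil\log(2p)/\varepsilon\rceil$. Then $p^{1/(2k)}\le e^{\varepsilon/2}\le1+\varepsilon$, and the theorem follows. ∎

## 7. Subgaussian tails are not enough

The sample size $m+\log p$ does not extend to all subgaussian vectors.

Let $m$ be a power of $2$ dividing $p$, and let $H$ be the symmetric $m\times m$ Sylvester–Hadamard matrix. Build a random vector from $p/m$ independent blocks. In each block, draw a random sign $\epsilon$ and then a vector from $N(0,I+\epsilon H/\sqrt m)$. The resulting vector $\xi$ has covariance $I$ and satisfies $\mathbb Ee^{\langle a,\xi\rangle}\le e^{|a|^2}$.

Let $M$ be the block diagonal $0/1$ mask that selects, in each block, the positions where $H_{ij}=1$. There are at least $m^2/2$ such positions per block. Let $\bar\epsilon_l$ be the average over the $n$ samples of the signs in block $l$. Condition on the signs, apply Jensen's inequality, and test each block on the constant unit vector. For $n\ge\log(p/m)$, this gives
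$$\mathbb E\|\Delta\|\ge\frac{\sqrt m}2\,\mathbb E\max_{l\le p/m}|\bar\epsilon_l|\gtrsim\sqrt{\frac{m\log(p/m)}n}.$$
So the product $m\log p$ in the first term of (2) is unavoidable for general subgaussian data, whereas for Gaussian data it becomes a sum.
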